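\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{A differentiation theorem for a measure of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a probability measure $\mu$ on a Cantor set $K\subset[1,2]$ of box dimension zero such that
\[
\lim_{t\to0^+}\int f(x+ta)\,d\mu(a)=f(x)\qquad\text{for almost every }x
\]
whenever $f$ is bounded or, more generally, exponentially integrable. The set $K$ is covered by $\exp((\log\frac1\delta)^{1/2+o(1)})$ intervals of length $\delta$. The earlier examples, due to {\L}aba--Pramanik and Shmerkin--Suomala, have dimension greater than $1/2$ and rest on $L^p$ maximal estimates. In dimension zero such estimates fail for every finite $p$, and we prove a restricted weak type inequality instead. We also show that some lower bound on the size of $K$ is needed: no set with covering numbers at most $\exp((\log\log\frac1\delta)^{O(1)})$ carries a measure that differentiates indicator functions.
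\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a Borel probability measure on $[1,2]$. For a Borel function $f$ on $\R$ and $t>0$, consider
\[
A_t^\mu f(x)=\int f(x+ta)\,d\mu(a),\qquad M_\mu f(x)=\sup_{t>0}A_t^\mu|f|(x).
\]
We say that $\mu$ \emph{differentiates} $f$ if
\begin{equation}\label{diff}
\lim_{t\to0^+}\int|f(x+ta)-f(x)|\,d\mu(a)=0\qquad\text{for almost every }x.
\end{equation}
A measure with bounded density differentiates every locally integrable function, by Lebesgue's theorem. When $\mu$ is singular, each average sees only a null set, and \eqref{diff} may fail even for indicator functions.

In higher dimensions, curvature makes differentiation along null sets possible, as in the spherical maximal theorems of Stein \cite{Stein} and Bourgain \cite{Bourgain}. The problem on the line goes back to the work of Aversa and Preiss on affine invariant density theorems (see \cite{AP} and the account in \cite[\S1.3.3]{LP}). The following result is due to {\L}aba and Pramanik \cite{LP} for $s>2/3$, and to Shmerkin and Suomala \cite{SS} in the remaining range.

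\begin{thm}\label{known}
For every $s\in(1/2,1]$ there is a probability measure $\mu$, supported on a compact null subset of $[1,2]$ of Hausdorff dimension $s$, such that $M_\mu$ is bounded on $L^p(\R)$ for all sufficiently large $p<\infty$. Consequently, $\mu$ differentiates $L^p(\R)$ for these $p$.
\end{thm}

\subsubsection*{Sets of small dimension}
{\L}aba and Pramanik left open whether their range of dimensions is optimal \cite[Remark 3]{LP}. Several partial results are available below dimension $1/2$. Using decoupling, {\L}aba \cite{Laba} obtained maximal estimates for Cantor measures of arbitrarily small positive dimension, with a loss of derivatives. Hochman \cite{Hochman} gave lower bounds for the dimension of unions of scaled copies of a Cantor set. Orponen--Shmerkin \cite{OS} and Cohen--Shmerkin--Wang--Zakharov \cite{CSWZ} recently proved sharp Furstenberg and projection estimates for spread-out families, which include uniformly perfect measures. Because of the losses in these estimates, they do not yield \eqref{diff}. Brokering Pinilla, Iosevich and Krause \cite{BIK} proved differentiation for self-similar Cantor measures, with $t$ restricted to a geometric sequence. In the negative direction, M\'ath\'e constructed Cantor sets of every dimension in $(0,1)$ for which a null set contains a scaled copy around every point (see \cite[Section 3]{Keleti}).

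If $M_\mu$ is bounded on $L^p$, then every set of positive $\mu$-measure has dimension at least $1/p$ \cite[Lemma 1.2]{SS}. Thus no argument that passes through an $L^p$ maximal estimate can reach dimension zero. This leaves the following question: \emph{is positive dimension necessary for the density theorem itself, or only for the $L^p$ estimates that have been used to prove it?}

\subsection{Differentiation in dimension zero}
Our main result shows that positive dimension is not necessary. We write $N(K,\delta)$ for the least number of closed intervals of length $\delta$ needed to cover $K$.

\begin{thm}\label{main}
There are a Cantor set $K\subset[1,2]$ and a probability measure $\mu$ with $\supp\mu=K$ such that
\begin{equation}\label{size}
\log N(K,\delta)\lesssim\Big(\log\frac1\delta\Big)^{1/2}\Big(\log\log\frac1\delta\Big)^{3}
\end{equation}
for all small $\delta>0$, and $\mu$ differentiates every Borel function $f$ for which $\exp(|f|^\alpha)$ is locally integrable for some $\alpha>0$.
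\end{thm}

By \eqref{size}, the Hausdorff, packing and box dimensions of $K$ all vanish. The theorem applies in particular to all bounded functions, so the Lebesgue density theorem holds along the dilates of $K$. The following inequality takes the place of an $L^p$ bound.

\begin{thm}\label{maximal}
The measure $\mu$ in Theorem \ref{main} can be chosen so that, for every $\alpha\in(0,1]$,
\begin{equation}\label{halo}
|\{x: M_\mu\one_E(x)>\lambda\}|\le\exp(C_\alpha\lambda^{-\alpha})\,|E|
\end{equation}
for all Borel sets $E\subset\R$ and all $\lambda\in(0,1)$.
\end{thm}

In particular, changing $f$ on a null set affects the family $(A_t^\mu f(x))_{t>0}$ only for a null set of $x$. Taking $\lambda=1/2$ in \eqref{halo}, we also obtain a zero-dimensional analogue of the theorem on unions of circles (see \cite{Keleti} for this circle of problems).

\begin{cor}\label{union}
Let $K$ be as above, and let $S,E\subset\R$. Suppose that for each $x\in S$ there is $t>0$ with $x+tK\subset E$. Then $|S|\lesssim|E|$.
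\end{cor}

All three statements follow from an estimate at a single frequency scale.

\begin{defn}
For $n\ge1$, let $\mathcal B_n$ be the set of continuous functions $f\in L^2(\R)$ such that $\|f\|_\infty\le1$ and $\supp\widehat f\subset\{\xi:2^{n-1}\le|\xi|\le2^{n+1}\}$.
\end{defn}

\begin{prop}\label{key}
There are a non-atomic probability measure $\nu$ on $[1,2]$ and a compact set $K_0\subset[1,2]$ satisfying \eqref{size}, with $\nu(K_0)\ge1/2$, for which the following holds. For every integer $\gamma\ge2$ there is $n_\gamma$ such that
\begin{equation}\label{single}
\Big|\Big\{x:\sup_{1\le t\le2}|A_t^\nu f(x)|>n^{-\gamma}\Big\}\Big|\le n^{-2}\|f\|_2^2
\end{equation}
whenever $n\ge n_\gamma$ and $f\in\mathcal B_n$.
\end{prop}

\subsection{Necessary conditions}
In Theorem \ref{main}, the class of functions cannot be enlarged to any $L^p$ with $p<\infty$, and the set $K$ cannot be made arbitrarily thin.

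\begin{thm}\label{nec}
Let $\mu$ be a probability measure supported on a compact set $K\subset[1,2]$.

\smallskip
\noindent{\rm(i)} If $K$ has box dimension zero, then there is a Borel function $f:\R\to[0,\infty]$, belonging to $L^p_{\rm loc}$ for every $p<\infty$, such that $\limsup_{t\to0^+}A_t^\mu f(x)=\infty$ for every $x$.

\smallskip
\noindent{\rm(ii)} Suppose that, for some $A\ge1$ and all small $\delta$,
\begin{equation}\label{toothin}
\log N(K,\delta)\lesssim\Big(\log\log\frac1\delta\Big)^{A}.
\end{equation}
Then for every $\eta\in(0,1)$ there is a $1$-periodic open set $E$ with $|E\cap[0,1]|<\eta$ such that, for every $x\in\R$, we have $x+tK\subset E$ for some arbitrarily small $t>0$. In particular, $\mu$ does not differentiate $\one_E$.
\end{thm}

Thus the critical size for the density theorem lies between \eqref{toothin} and \eqref{size}. We do not determine it more precisely, and we do not claim that the exponent $1/2$ in \eqref{size} is optimal.

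\subsubsection*{Novelty of the approach}
The measure $\nu$ is built on a binary tree in which every node has a heavy child and a light child, both placed at random. Placing children with uniform marginals is a standard device (see \cite{LP09,SS}). A mixture of two such offspring systems with unequal weights, together with the use of the squared cylinder masses in Hoeffding's inequality, appears in Lee--Lee \cite[Section 4]{LL}. Here the weight of the light child tends to zero, which is what makes the dimension vanish.

The arguments in \cite{LP,SS} estimate intersections of several affine copies of the support. We use no such estimate, and our proof has two different ingredients.

The first is deterministic. We follow a large value of $A_t^\nu f(x)$ down the tree by means of a Hilbert space valued martingale. At most levels the martingale hardly moves, and at each of these levels the light child determines one more digit of $t$. This reduces \eqref{single}, at a cost of $e^{O(\sqrt n)}$, to a problem about short pieces of $\nu$. The localization used in this step is related to the parallel decoupling in \cite{Laba}, and the count of exceptional levels is reminiscent of the count of singular scales in \cite{OS,CSWZ}.

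The second ingredient is probabilistic. On a short interval, a function in $\mathcal B_n$ has far fewer degrees of freedom than there are independent pieces of $\nu$. It can therefore correlate with only a very small proportion of them, and this gain outweighs the cost of the first step.

\subsubsection*{Organization}
Section \ref{sec2} derives Theorems \ref{main} and \ref{maximal} and Corollary \ref{union} from Proposition \ref{key}. In Section \ref{sec3} we construct $\nu$ and reduce Proposition \ref{key} to Propositions \ref{det} and \ref{prob}. These are proved in Sections \ref{sec4} and \ref{sec5}, respectively. Section \ref{sec6} contains the proof of Theorem \ref{nec}.

\subsection*{Notation}
We write $|E|$ for outer Lebesgue measure and $\widehat f(\xi)=\int e^{-2\pi ix\xi}f(x)\,dx$. The notation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The constants $C$ and $c$ are positive and may change from line to line.

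\section{Maximal bound and differentiation: Proofs of Theorems \ref{main} and \ref{maximal}}\label{sec2}

Let $\nu$ and $K_0$ be given by Proposition \ref{key}, and set
\[
\mu=\nu(K_0)^{-1}\,\nu|_{K_0},\qquad K=\supp\mu\subset K_0.
\]
Then $K$ satisfies \eqref{size}, so it is nowhere dense. It has no isolated points because $\mu$ has no atoms. Hence $K$ is a Cantor set. Note also that $M_\mu f\le2M_\nu f$.

\subsection{Proof of Theorem \ref{maximal}}
It suffices to show that
\begin{equation}\label{smoothhalo}
|\{M_\nu f>\lambda\}|\le\exp(C_\alpha\lambda^{-\alpha})\|f\|_1
\end{equation}
for $f\in C_c^\infty(\R)$ with $0\le f\le1$. Indeed, \eqref{halo} then follows for open sets by monotone convergence, and for Borel sets by outer regularity.

We pass from one scale to all scales by the usual Littlewood--Paley argument (cf.\ \cite{Bourgain}). Choose $\psi\in C_c^\infty([-2,2])$ with $\psi=1$ on $[-1,1]$. For $m\in\Z$, let $S_m$ be the Fourier multiplier operator with symbol $\psi(2^{-m}\xi)$, and let $\Delta_m=S_m-S_{m-1}$. Then
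\[
\|\Delta_mf\|_\infty\le C_0,\qquad\sum_{m\in\Z}\|\Delta_mf\|_2^2\lesssim\|f\|_2^2\le\|f\|_1,
\]
where $C_0\ge1$ depends only on $\psi$. Fix an integer $\gamma\ge1+1/\alpha$, and let $n_0\ge n_\gamma$ be the least integer with $C_0\sum_{n>n_0}n^{-\gamma}\le\lambda/2$. Then $n_0\le C_\alpha\lambda^{-\alpha}$.

For $l\in\Z$ and $t\in[2^{-l},2^{1-l}]$, we write
\[
A_t^\nu f=A_t^\nu S_{l+n_0}f+\sum_{n>n_0}A_t^\nu\Delta_{l+n}f.
\]
The kernel of $S_m$ is bounded by $C2^m(1+2^m|y|)^{-2}$, and $|ta|\le2^{2-l}$ for $a\in[1,2]$. So the first term is at most $C4^{n_0}M_{HL}f$, where $M_{HL}$ is the Hardy--Littlewood maximal operator.

The function $x\mapsto C_0^{-1}\Delta_{l+n}f(2^{-l}x)$ belongs to $\mathcal B_n$. By \eqref{single} and rescaling, the set
\[
X_{l,n}=\Big\{x:\sup_{2^{-l}\le t\le2^{1-l}}|A_t^\nu\Delta_{l+n}f(x)|>C_0n^{-\gamma}\Big\}
\]
has measure at most $n^{-2}\|\Delta_{l+n}f\|_2^2$. Outside the union of the sets $X_{l,n}$ with $l\in\Z$ and $n>n_0$, we have $M_\nu f\le C4^{n_0}M_{HL}f+\lambda/2$. Therefore
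\[
|\{M_\nu f>\lambda\}|\lesssim4^{n_0}\lambda^{-1}\|f\|_1+\sum_{n>n_0}n^{-2}\sum_{l\in\Z}\|\Delta_{l+n}f\|_2^2\lesssim4^{n_0}\lambda^{-1}\|f\|_1.
\]
This gives \eqref{smoothhalo}. \qed

\medskip
Corollary \ref{union} follows at once, since $S\subset\{M_\mu\one_V>1/2\}$ for every open set $V\supset E$.

\subsection{Proof of Theorem \ref{main}}
Since \eqref{diff} is a local statement, we may assume that $f$ has compact support. We may also assume $\alpha\le1$. Let $Lf(x)$ denote the upper limit, as $t\to0^+$, of the integral in \eqref{diff}.

Suppose first that $|f|\le1$. By Lusin's theorem, there are an open set $E$ of arbitrarily small measure and a continuous function $g$, with $|g|\le1$, such that $f=g$ outside $E$. For $x\notin E$ we have $Lf(x)\le2M_\mu\one_E(x)$. Thus \eqref{halo} gives
\[
|\{Lf>2\lambda\}|\le(1+e^{C_1/\lambda})|E|
\]
for each $\lambda\in(0,1)$. Letting $|E|\to0$, we conclude that $Lf=0$ almost everywhere. This proves the theorem for bounded $f$.

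In general, let $E_j=\{|f|>2^j\}$, so that $|E_j|\lesssim_f\exp(-2^{j\alpha})$. Applying \eqref{halo} with exponent $\alpha/4$, we get
\[
\sum_{j\ge1}|\{M_\mu\one_{E_j}>4^{-j}\}|\lesssim_f\sum_{j\ge1}\exp(C2^{j\alpha/2}-2^{j\alpha})<\infty.
\]
By the Borel--Cantelli lemma, for almost every $x$ we have $M_\mu\one_{E_j}(x)\le4^{-j}$ and $x\notin E_j$ for all large $j$. Since $f\one_{\R\setminus E_m}$ is bounded for each $m$, it follows that for almost every $x$ and all large $m$,
\[
Lf(x)\le M_\mu(f\one_{E_m})(x)\le\sum_{j\ge m}2^{j+1}4^{-j}.
\]
Letting $m\to\infty$ completes the proof. \qed

\section{Construction of the measure and preliminary reductions}\label{sec3}

\subsection{Setup}
For $j\ge0$, set
\[
q_j=\frac{(\log(j+j_0))^2}{\sqrt{j+j_0}},\qquad Q_j=\sum_{l<j}q_l,
\]
where the constant $j_0$ is so large that $(q_j)$ is decreasing and $q_0\le1/2$. Then $Q_j\sim\sqrt j(\log j)^2$ for $j\ge2$.

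\subsubsection*{Words and weights}
We consider finite words $v=(v_0,\dots,v_{j-1})$ in the letters $0$ and $1$. We write $|v|=j$ for the length of $v$, and $v|_l$ for its prefix of length $l$. The notation $b\succeq v$ means that $v$ is a prefix of $b$. Put $p_l(0)=1-q_l$ and $p_l(1)=q_l$, and define
\[
w_v=\prod_{l<|v|}p_l(v_l),\qquad w(b|v)=w_b/w_v\quad(b\succeq v).
\]
Since $p_l(0)^2+p_l(1)^2\le1-q_l$, for $m\ge|v|$ we have
\begin{equation}\label{squares}
\sum_{b\succeq v,\ |b|=m}w(b|v)^2\le\exp\big(-(m-|v|)q_m\big).
\end{equation}

\subsubsection*{Random intervals}
To the finite words $v$ we attach independent random variables $U_v$, each uniformly distributed on $\{0,1,2,3\}$. Set $a_\varnothing=1$. For $|v|=j$ and $u\in\{0,1\}$, set
\[
a_{vu}=a_v+4^{-j-1}\big((U_v+2u)\bmod4\big),\qquad I_v=[a_v,a_v+4^{-j}].
\]
The intervals $I_{v0}$ and $I_{v1}$ lie in $I_v$, and their left endpoints are $4^{-j}/2$ apart. Hence
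\begin{equation}\label{sep}
\tfrac14\,4^{-j}\le|a-a'|\le\tfrac34\,4^{-j},\qquad a\in I_{v0},\ a'\in I_{v1}.
\end{equation}

\subsubsection*{The induced measure}
Let $\nu$ be the probability measure with $\nu(I_v)=w_v$ for every $v$. It has no atoms, because $w_v\le e^{-Q_{|v|}}$. Put $\nu_v=w_v^{-1}\nu|_{I_v}$, and let $\rho_v$ be the image of $\nu_v$ under the map $a\mapsto4^{|v|}(a-a_v)$.

The measure $\rho_v$ is supported on $[0,1]$ and depends only on the variables $U_b$ with $b\succeq v$. In particular, the measures $\rho_v$ with $|v|=j$ are independent of each other and of the variables $U_b$ with $|b|<j$. Along any fixed infinite word, the digits $(U_v+2u)\bmod4$ are independent and uniformly distributed. Averaging over infinite words, we obtain
\begin{equation}\label{mean}
\mathbb E\int h\,d\rho_v=\int_0^1h(s)\,ds,\qquad h\in C([0,1]).
\end{equation}

\subsection{A thin set of positive measure}

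\begin{lem}\label{thin}
For every realization of $(U_v)$, there is a compact set $K_0\subset[1,2]$ that satisfies \eqref{size} and has $\nu(K_0)\ge1/2$.
\end{lem}

\begin{proof}
Let $\mathrm n(v)$ be the number of ones in $v$. We have
\[
\sum_{|v|=j}w_ve^{\mathrm n(v)}=\prod_{l<j}(1+(e-1)q_l)\le e^{(e-1)Q_j}.
\]
So the words of length $j$ with $\mathrm n(v)>2Q_j+L$ have total weight at most $e^{-L-(3-e)Q_j}$. Choose $L$ so large that the sum of these bounds over $j\ge1$ is at most $1/2$, and define
\[
K_0=\bigcap_{j\ge1}\ \bigcup\{I_v:|v|=j,\ \mathrm n(v)\le2Q_j+L\}.
\]
Then $\nu(K_0)\ge1/2$ and $N(K_0,4^{-j})\le(j+1)^{2Q_j+L}$, which implies \eqref{size}.
\end{proof}

\subsection{Parameters}
Fix an integer $\gamma\ge2$. Until the end of Section \ref{sec5}, the integer $n$ is sufficiently large in terms of $\gamma$, and constants may depend on $\gamma$ but not on $n$. We set
\begin{equation}\label{param}
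\begin{gathered}
R=2^n,\qquad\lambda=n^{-\gamma},\qquad\sigma=\lambda^5,\qquad W=\lambda^{-6},\qquad q=q_n,\\
D=\lceil\log_4W\rceil,\qquad k_1=\lfloor n/2\rfloor-D,\qquad k=k_1-\lceil\sqrt n\rceil,\qquad B=4^{-k}R.
\end{gathered}
\end{equation}
These satisfy
\begin{equation}\label{sizes}
q\sim\frac{(\log n)^2}{\sqrt n},\qquad D\sim\log n,\qquad k\ge\frac n3,\qquad\frac{4^{k_1}}R\le\frac1W,\qquad1\le B\le e^{2\sqrt n}.
\end{equation}
By Bernstein's inequality, every $f\in\mathcal B_n$ satisfies
\begin{equation}\label{bern}
\|f'\|_\infty\le4\pi R.
\end{equation}
For $f\in\mathcal B_n$ and $|v|=k$, define
\[
G_v(y,t)=\int f(y+t(a-a_v))\,d\nu_v(a),\qquad E_v=\Big\{y:\sup_{1\le t\le2}|G_v(y,t)|>\frac\sigma2\Big\}.
\]
Thus $E_v$ is the set of positions at which $f$ correlates with some dilate of the short piece $\nu_v$.

\subsection{Proof of Proposition \ref{key}}
We use the following two propositions.

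\begin{prop}\label{det}
For every realization of $(U_v)$, all large $n$, and all $f\in\mathcal B_n$,
\[
\Big|\Big\{x:\sup_{1\le t\le2}|A_t^\nu f(x)|>\lambda\Big\}\Big|\le e^{C\sqrt n}\sum_{|v|=k}w_v|E_v|.
\]
\end{prop}

\begin{prop}\label{prob}
Almost surely, for all large $n$ and all $f\in\mathcal B_n$,
\[
\sum_{|v|=k}w_v|E_v|\le e^{C\sqrt n-\sqrt n\log n}\|f\|_2^2.
\]
\end{prop}

Choose a realization for which the conclusion of Proposition \ref{prob} holds for every integer $\gamma\ge2$. Combining the two propositions gives \eqref{single}, because $e^{C\sqrt n-\sqrt n\log n}\le n^{-2}$ for large $n$. Together with Lemma \ref{thin}, this proves Proposition \ref{key}. \qed

\section{Counting dilations: Proof of Proposition \ref{det}}\label{sec4}

In this section, the realization of $(U_v)$ and the function $f\in\mathcal B_n$ are fixed. We write $\|\cdot\|$ for the norm of $L^2(\R)$, and $T_hZ=Z(\cdot+h)$.

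\subsection{A martingale on the tree}
Fix a real Schwartz function $\phi$ with $\|\phi\|=1$, $\phi(0)\ne0$ and $\supp\widehat\phi\subset[-1/4,1/4]$. Put $\phi_W(s)=W^{-1/2}\phi(s/W)$. For a point $z=(x,t)\in\R\times[1,2]$ and a word $v$, define
\[
F_v(z,s)=\int f(x+ta+s/R)\,d\nu_v(a),\qquad Z_v(z)=\phi_W\,F_v(z,\cdot)\in L^2(\R).
\]
We have $|F_v|\le1$, and the Fourier transform of $F_v(z,\cdot)$ is supported in $\{1/2\le|\xi|\le2\}$. Hence
\begin{equation}\label{Zbasic}
\|Z_v(z)\|\le1,\qquad\supp\widehat{Z_v(z)}\subset\{1/4\le|\xi|\le9/4\}.
\end{equation}
For every $m\ge|v|$ we have $Z_v=\sum_bw(b|v)Z_b$, where the sum runs over the words $b\succeq v$ of length $m$. Consequently,
\begin{equation}\label{pyth}
\sum_bw(b|v)\|Z_b\|^2=\|Z_v\|^2+\sum_bw(b|v)\|Z_b-Z_v\|^2.
\end{equation}

By \eqref{bern}, the function $F_\varnothing(z,\cdot)$ is $4\pi$-Lipschitz. If $|A_t^\nu f(x)|>\lambda/2$, then $|F_\varnothing(z,s)|\ge\lambda/4$ for $|s|\le\lambda/(16\pi)$, and so $\|Z_\varnothing(z)\|\gtrsim\lambda^{3/2}W^{-1/2}=\lambda^{9/2}$. For large $n$, this shows that
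\begin{equation}\label{signal}
|A_t^\nu f(x)|>\lambda/2\quad\Longrightarrow\quad\|Z_\varnothing(x,t)\|\ge2\sigma.
\end{equation}

\subsection{Admissible words}
Set
\[
\kappa=2^{-20}q,\qquad J=\Big\lceil\frac{2\log(1/\sigma)}{\log(1+\kappa)}\Big\rceil.
\]
Then $(1+\kappa)^{-J}\le\sigma^2$, and \eqref{sizes} gives
\begin{equation}\label{Jsize}
J\lesssim\sqrt n/\log n.
\end{equation}

\begin{defn}
A word $v$ is \emph{stable at $z$} if
\[
\sum_{b\succeq v,\ |b|=|v|+D}w(b|v)\,\|Z_b(z)-Z_v(z)\|^2\le\kappa\,\|Z_v(z)\|^2.
\]
Given $z$ and a word $\omega$ of length $k$, we define a walk on the levels $\{0,\dots,k\}$ which starts at $0$ and ends at $k$. Suppose that the walk is at level $j<k$. If $j\le k-D$ and $\omega|_j$ is not stable at $z$, then the walk \emph{jumps} to $j+D$. Otherwise it moves to $j+1$.

We say that $\omega$ is \emph{admissible for $z$} if the walk makes at most $J$ jumps and $\|Z_{\omega|_j}(z)\|\ge\sigma$ at every visited level $j$, including $0$ and $k$.
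\end{defn}

\begin{lem}\label{many}
If $\|Z_\varnothing(z)\|\ge2\sigma$, then the words that are admissible for $z$ have total weight at least $3\sigma^2$.
\end{lem}

\begin{proof}
Choose a word $\omega$ of length $k$ at random, with probabilities $w_\omega$. Let $j_r$ be the level of the walk after $r$ steps, and let $J_r$ be the number of jumps among these steps. The step taken from level $j_r$ is determined by $\omega|_{j_r}$. Consider
\[
Y_r=(1+\kappa)^{-J_r}\,\|Z_{\omega|_{j_r}}(z)\|^2.
\]
By \eqref{pyth}, an ordinary step does not decrease the conditional mean of the squared norm, and a jump multiplies it by at least $1+\kappa$. Thus $(Y_r)$ is a submartingale.

Stop at the first time $\tau$ at which $\|Z_{\omega|_{j_\tau}}(z)\|<\sigma$ or $j_\tau=k$. If $\omega$ is not admissible, then either $\|Z_{\omega|_{j_\tau}}(z)\|<\sigma$ or $J_\tau>J$, and in both cases $Y_\tau\le\sigma^2$. If $\omega$ is admissible, then $Y_\tau\le1$. Since $\tau\le k$, optional stopping gives
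\[
4\sigma^2\le Y_0\le\mathbb EY_\tau\le\sigma^2+\sum_{\omega\text{ admissible}}w_\omega.\qedhere
\]
\end{proof}

\subsection{Stable levels determine the dilation}
Put $d_j=4^j/(32R)$, so that $d_{j+1}=4d_j$.

\begin{lem}\label{test}
Let $|v|=j\le k-D$, $a^*\in I_v$, $y\in\R$, and $t,t'\in[1,2]$. Set $z=(y-ta^*,t)$ and $z'=(y-t'a^*,t')$. Suppose that $v$ is stable at both $z$ and $z'$, and that
\[
m:=\max\{\|Z_v(z)\|,\|Z_v(z')\|\}\ge\sigma.
\]
Then $|t-t'|\notin[d_j,d_{j+1}]$.
\end{lem}

\begin{proof}
By symmetry, we may assume $m=\|Z_v(z)\|$. Let $\theta=t'-t$, and suppose that $d_j\le|\theta|\le d_{j+1}$.

For $b\succeq v$ with $|b|=j+D$, put $h_b=R\theta(a_b-a^*)$. Then $|h_b|\le1/8$. For $a\in I_b$ we have
\[
y+t'(a-a^*)=y+t(a-a^*)+h_b/R+\theta(a-a_b),
\]
and $|\theta(a-a_b)|\le4^{-D}/(8R)\le1/(8RW)$. Thus \eqref{bern} gives
\[
|F_b(z',s)-F_b(z,s+h_b)|\le2/W
\]
for all $s$. Moreover, $\|T_{h_b}\phi_W-\phi_W\|\le\|\phi'\|/W$. It follows that
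\begin{equation}\label{shift}
\|Z_b(z')-T_{h_b}Z_b(z)\|\le C/W.
\end{equation}

Let $u\in\{0,1\}$. The weights $w(b|v)$ of the words $b\succeq vu$ of length $j+D$ add up to $p_j(u)\ge q$. By stability, the weighted average of $\|Z_b(z)-Z_v(z)\|^2$ over these words is at most $\kappa m^2/q=2^{-20}m^2$. The same holds at $z'$. By the Cauchy--Schwarz inequality, one of these words, say $b_u$, satisfies
\[
\|Z_{b_u}(z)-Z_v(z)\|+\|Z_{b_u}(z')-Z_v(z')\|\le2^{-9}m.
\]
Together with \eqref{shift}, this gives
\[
\|T_{h_{b_u}}Z_v(z)-Z_v(z')\|\le2^{-9}m+C/W,\qquad u=0,1.
\]
Translations are unitary. So, with $h=h_{b_1}-h_{b_0}=R\theta(a_{b_1}-a_{b_0})$, we obtain
\begin{equation}\label{almostinv}
\|T_hZ_v(z)-Z_v(z)\|\le2^{-8}m+2C/W.
\end{equation}

On the other hand, $1/128\le|h|\le3/32$ by \eqref{sep}. If $1/4\le|\xi|\le9/4$, then $2^{-9}\le|h\xi|\le1/2$, and hence
\[
|e^{2\pi ih\xi}-1|\ge4|h\xi|\ge2^{-7}.
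\]
By \eqref{Zbasic} and Plancherel's theorem, the left side of \eqref{almostinv} is at least $2^{-7}m$. Therefore $m\lesssim1/W=\lambda^6$. For large $n$ this contradicts $m\ge\sigma=\lambda^5$.
\end{proof}

For $|\omega|=k$ and $y\in\R$, let
\[
\mathcal T(\omega,y)=\{t\in[1,2]:\omega\text{ is admissible for }(y-ta_\omega,t)\}.
\]

\begin{lem}\label{list}
For all $\omega$ and $y$, we have $|\mathcal T(\omega,y)|\le e^{C\sqrt n}R^{-1}$.
\end{lem}

\begin{proof}
We partition $\mathcal T(\omega,y)$ according to the set $\Lambda$ of levels from which the walk jumps. There are at most $(k+1)^J$ classes $\mathcal T_\Lambda$, and the set $\Lambda$ determines the whole walk.

Fix $\Lambda$. Call a level $j<k$ \emph{tested} if it is visited, $j\le k-D$, and $j\notin\Lambda$. At most $D(J+1)$ of the levels $0,\dots,k-1$ are not tested. If $j$ is tested and $t,t'\in\mathcal T_\Lambda$, then Lemma \ref{test} applies with $v=\omega|_j$ and $a^*=a_\omega$. It shows that $|t-t'|\notin[d_j,d_{j+1}]$.

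Let $N_j$ be the least number of subsets of $\mathcal T_\Lambda$, each of diameter at most $d_j$, needed to cover $\mathcal T_\Lambda$. We always have $N_j\le4N_{j+1}$. If $j$ is tested, then a subset of $\mathcal T_\Lambda$ of diameter at most $d_{j+1}$ has diameter at most $d_j$, so $N_j\le N_{j+1}$. Finally, $N_k\le1+1/d_k\le33B$. Hence
\[
|\mathcal T_\Lambda|\le N_0d_0\lesssim4^{D(J+1)}BR^{-1}.
\]
By \eqref{sizes} and \eqref{Jsize}, we have $(k+1)^J4^{D(J+1)}B\le e^{C\sqrt n}$. Summing over $\Lambda$ proves the lemma.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{det}}
Let $X$ be the set to be estimated, and let
\[
\Omega=\{(x,t)\in\R\times[1,2]:|A_t^\nu f(x)|>\lambda/2\}.
\]
By \eqref{bern}, the map $t\mapsto A_t^\nu f(x)$ is $8\pi R$-Lipschitz. Thus $|\Omega|\gtrsim\lambda R^{-1}|X|$.

Each $Z_v$ is continuous in $z$, so admissibility is a Borel condition. Using \eqref{signal}, Lemma \ref{many}, the change of variables $y=x+ta_\omega$, and Lemma \ref{list}, we obtain
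\begin{equation}\label{count}
3\sigma^2|\Omega|\le\sum_{|\omega|=k}w_\omega\int|\mathcal T(\omega,y)|\,dy\le e^{C\sqrt n}R^{-1}\sum_{|\omega|=k}w_\omega\,|\{y:\mathcal T(\omega,y)\ne\emptyset\}|.
\end{equation}

If $t\in\mathcal T(\omega,y)$, then $\|Z_\omega(y-ta_\omega,t)\|\ge\sigma$. Hence
\[
\sigma^2\le\int\phi_W(s)^2\,|G_\omega(y+s/R,t)|^2\,ds\le\frac{\sigma^2}4+\int\phi_W(s)^2\,\one_{E_\omega}(y+s/R)\,ds.
\]
As a function of $y$, the last integral has $L^1$ norm $|E_\omega|$. By Chebyshev's inequality,
\[
|\{y:\mathcal T(\omega,y)\ne\emptyset\}|\le2\sigma^{-2}|E_\omega|.
\]
We insert this into \eqref{count}. Since $\lambda^{-1}\sigma^{-4}$ is a power of $n$, the proposition follows. \qed

\section{Correlation with short pieces: Proof of Proposition \ref{prob}}\label{sec5}

We use Hoeffding's inequality \cite{Hoeffding} in the following form. Let $X_l$ be finitely many independent complex random variables with $|X_l|\le1$, and let $c_l>0$. Then, for $\tau>0$,
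\begin{equation}\label{hoeff}
\mathbb P\Big(\Big|\sum_lc_l(X_l-\mathbb EX_l)\Big|>\tau\Big)\le4\exp\Big(-\frac{\tau^2}{4\sum_lc_l^2}\Big).
\end{equation}

\subsection{Local profiles}
Let $f\in\mathcal B_n$. Choose $\chi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on $\{1/2\le|\xi|\le2\}$. The multiplier $\chi(\xi/R)/(2\pi i\xi)$ has a kernel with $L^1$ norm $O(1/R)$, so $f$ has a primitive of size $O(1/R)$. Thus there is an absolute constant $C_*$ such that $|\int_If|\le C_*/R$ for every bounded interval $I$.

Let $\mathcal G$ be the class of $4\pi B$-Lipschitz functions $g:[0,2]\to\mathbb C$ such that
\[
|g|\le1,\qquad\Big|\int_Ig\Big|\le\frac{C_*}B\quad\text{for every interval }I\subset[0,2].
\]
This class does not depend on $f$ or on $(U_v)$. For every $y\in\R$, the function $g_y(s)=f(y+4^{-k}s)$ belongs to $\mathcal G$, and
\begin{equation}\label{profile}
G_v(y,t)=\int g_y(ts)\,d\rho_v(s),\qquad|v|=k.
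\end{equation}
For $g\in\mathcal G$, write
\[
\Gamma_v(g)=\sup_{1\le t\le2}\Big|\int g(ts)\,d\rho_v(s)\Big|,
\]
and put $\varepsilon=e^{-\sqrt n\log n}$.

\subsection{One profile and one piece}

\begin{lem}\label{onepiece}
If $g\in\mathcal G$ and $|v|=k$, then $\mathbb P(\Gamma_v(g)>\sigma/4)\le\varepsilon/2$.
\end{lem}

\begin{proof}
Fix $t\in[1,2]$, and condition on the variables $U_b$ with $|b|<k_1$. This fixes the intervals $I_b$ with $|b|=k_1$. We have
\[
\int g(ts)\,d\rho_v(s)=\sum_{b\succeq v,\ |b|=k_1}w(b|v)X_b,\qquad X_b=\int g\big(t4^k(a-a_v)\big)\,d\nu_b(a).
\]
The variables $X_b$ are conditionally independent, and $|X_b|\le1$. By \eqref{mean}, the conditional mean of $X_b$ is the average of $g$ over an interval of length $t4^{k-k_1}$. By \eqref{sizes}, its modulus is at most
\[
C_*4^{k_1-k}/B=C_*4^{k_1}/R\le C_*/W\le\sigma/16.
\]
Moreover, \eqref{squares} and \eqref{sizes} give
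\[
\sum_bw(b|v)^2\le e^{-q\sqrt n}\le e^{-c(\log n)^2}.
\]
Since $\sigma=n^{-5\gamma}$, inequality \eqref{hoeff} with $\tau=\sigma/16$ yields
\[
\mathbb P\Big(\Big|\int g(ts)\,d\rho_v(s)\Big|>\frac\sigma8\Big)\le4\exp\big(-2^{-10}\sigma^2e^{c(\log n)^2}\big)\le e^{-n}.
\]

The integral here is a $4\pi B$-Lipschitz function of $t$. So if $\Gamma_v(g)>\sigma/4$, then its modulus exceeds $\sigma/8$ at some point of a fixed grid in $[1,2]$ with $O(B/\sigma)$ points. By the union bound, the probability of this is at most $e^{C\sqrt n-n}\le\varepsilon/2$.
\end{proof}

\subsection{All profiles at once}

\begin{lem}\label{allprofiles}
Almost surely, for all large $n$ and every $g\in\mathcal G$,
\[
\sum_{|v|=k}w_v\,\one_{\{\Gamma_v(g)>\sigma/2\}}\le\varepsilon.
\]
\end{lem}

\begin{proof}
First fix $g\in\mathcal G$. The events $\{\Gamma_v(g)>\sigma/4\}$ with $|v|=k$ are independent, and each has probability at most $\varepsilon/2$ by Lemma \ref{onepiece}. By \eqref{squares} and \eqref{sizes},
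\[
\sum_{|v|=k}w_v^2\le e^{-kq}\le e^{-c\sqrt n(\log n)^2}.
\]
Applying \eqref{hoeff} with $\tau=\varepsilon/2$, we obtain
\begin{equation}\label{oneg}
\mathbb P\Big(\sum_{|v|=k}w_v\one_{\{\Gamma_v(g)>\sigma/4\}}>\varepsilon\Big)\le4\exp\Big(-\frac{\varepsilon^2}{16}\,e^{c\sqrt n(\log n)^2}\Big)\le\exp\big(-e^{\sqrt n\log n}\big).
\end{equation}

Next, we round the values of each $g\in\mathcal G$ to precision $c\sigma$ on a grid of spacing $c\sigma/B$. If $c$ is small, two functions with the same rounded values differ by at most $\sigma/4$ everywhere. Choosing one function from each nonempty class, we get a $\sigma/4$-net $\mathcal G_0\subset\mathcal G$ in the uniform norm with
\[
\log\#\mathcal G_0\lesssim(B/\sigma)\log(1/\sigma)\le e^{3\sqrt n}.
\]
The probability that the event in \eqref{oneg} occurs for some $g\in\mathcal G_0$ is therefore at most $\exp(Ce^{3\sqrt n}-e^{\sqrt n\log n})$. This is summable in $n$. By the Borel--Cantelli lemma, almost surely none of these events occurs when $n$ is large.

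Finally, if $g\in\mathcal G$ and $g_0\in\mathcal G_0$ are within $\sigma/4$ of each other, then $\Gamma_v(g)>\sigma/2$ implies $\Gamma_v(g_0)>\sigma/4$. The lemma follows.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{prob}}
Suppose that the conclusion of Lemma \ref{allprofiles} holds for $n$. Let $f\in\mathcal B_n$ and $E^*=\bigcup_{|v|=k}E_v$. By \eqref{profile}, we have $\sum_vw_v\one_{E_v}(y)\le\varepsilon$ for every $y$. Hence
\[
\sum_{|v|=k}w_v|E_v|\le\varepsilon|E^*|.
\]
If $y\in E^*$, then $|f|>\sigma/2$ at some point of $[y,y+2\cdot4^{-k}]$. By \eqref{bern}, we have $|f|\ge\sigma/4$ within distance $\sigma/(16\pi R)\le4^{-k}$ of that point. Thus
\[
\int_{|y'-y|\le3\cdot4^{-k}}|f(y')|^2\,dy'\gtrsim\sigma^3R^{-1},\qquad y\in E^*.
\]
Integrating in $y$ gives $|E^*|\lesssim B\sigma^{-3}\|f\|_2^2\le e^{C\sqrt n}\|f\|_2^2$, which proves the proposition. \qed

\begin{rem}
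In terms of the light weight $q$, the loss in Section \ref{sec4} is $\exp(O((\log n)^2/q))$, whereas the number of independent pieces allows a gain of order $\exp(-cqn)$. The gain prevails when $q$ is somewhat larger than $n^{-1/2}$. This accounts for the exponent $1/2$ in \eqref{size}.
\end{rem}

\section{Necessary conditions: Proof of Theorem \ref{nec}}\label{sec6}

\subsection{Failure in $L^p$}
We use a periodic version of the test in \cite[Lemma 1.2]{SS}. Let $\delta_j=2^{-j}$ and $N_j=N(K,\delta_j)$. There is $c_j\in K$ with $\mu([c_j-\delta_j,c_j+\delta_j])\ge1/N_j$. Define
\[
P_j=\{y:\operatorname{dist}(y,\delta_j\Z)\le2\delta_j^2\},\qquad f=\sum_{j\ge1}jN_j\one_{P_j}.
\]
The function $f$ is $1$-periodic. Since $N_j=2^{o(j)}$, for every $p\in[1,\infty)$ we have
\[
\|f\|_{L^p([0,1])}\le\sum_{j\ge1}jN_j(4\delta_j)^{1/p}<\infty.
\]
As $c_j\ge1$, for every $x$ there is $t\in[\delta_j,2\delta_j]$ with $x+tc_j\in\delta_j\Z$. Then $x+ta\in P_j$ whenever $|a-c_j|\le\delta_j$, and so $A_t^\mu f(x)\ge j$. This proves (i).

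\subsection{Failure of the density theorem}
The construction is an iteration of venetian blinds (cf.\ \cite{Falconer}). Let $g\ge10$ be an integer, and put
\[
m=N(K,1/g),\qquad\delta=g^{-m-1}.
\]
Choose $c_1,\dots,c_m\in K$ so that every point of $K$ is within $1/g$ of one of them. Set $\beta_0=0$ and $\beta_l=-1/c_l$ for $1\le l\le m$. Writing $\{\cdot\}$ for the fractional part, define
\[
t_g(x)=\frac3g+\sum_{l=1}^m(\beta_l-\beta_{l-1})\,g^{-l}\{g^lx\}.
\]
This function is $1$-periodic. Since $|\beta_l-\beta_{l-1}|\le1$, we have $1/g\le t_g\le5/g$.

Let $a\in K$, and choose $l$ with $|a-c_l|\le1/g$. On an interval $I=[rg^{-l},(r+1)g^{-l})$ with $r\in\Z$, the first $l$ terms of the sum form an affine function of slope $\beta_l$. The remaining terms add up to at most $2g^{-l-1}$ in absolute value. As $|1+a\beta_l|\le1/g$, the image of $I$ under $x\mapsto x+at_g(x)$ lies in an interval of length $9g^{-l-1}$. Since $\delta\le g^{-l-1}$, the open $\delta$-neighborhood $V(a)$ of the set $\{x+at_g(x):0\le x<1\}$ satisfies
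\[
|V(a)|\le g^l\cdot11g^{-l-1}=11/g.
\]

Now choose $N(K,\delta)$ points $a\in K$ so that every point of $K$ is within $\delta$ of one of them. Let $V_g$ be the union of the corresponding sets $V(a)$. Since $t_g<1$, the open set $V_g+\Z$ contains $x+t_g(x)K$ for every $x\in\R$. Moreover,
\begin{equation}\label{blind}
|(V_g+\Z)\cap[0,1]|\le|V_g|\le11N(K,\delta)/g.
\end{equation}

We apply \eqref{toothin} twice. At scale $1/g$, it gives
\[
\log\log(1/\delta)=\log(m+1)+\log\log g\lesssim(\log\log g)^A.
\]
At scale $\delta$, it then gives $\log N(K,\delta)\lesssim(\log\log g)^{A^2}=o(\log g)$. So the right side of \eqref{blind} tends to $0$ as $g\to\infty$.

Choose $g_j\to\infty$ with $\sum_j|V_{g_j}|<\eta$, and let $E=\bigcup_j(V_{g_j}+\Z)$. For every $x$ we have $x+t_{g_j}(x)K\subset E$, and $t_{g_j}(x)\to0$. Hence $\limsup_{t\to0^+}A_t^\mu\one_E(x)=1$ for every $x$, while $\one_E$ vanishes on a set of positive measure. This proves (ii). \qed

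\end{document}
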